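\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,a4wide}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\matQ}{\mathbb{Q}}
\newcommand{\matC}{\mathbb{C}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title[First homology of hyperbolic four-manifolds]{Finitely presented groups \\ and the first homology of hyperbolic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finitely presented group is the quotient of the fundamental group of a closed orientable hyperbolic four-manifold by a normal subgroup whose first homology with $\matZ[1/2]$ coefficients vanishes. In particular, there are infinitely many such manifolds with $b_1=0$, every finite group acts freely on one of them, and some of them form a tower with a uniform spectral gap on $1$-forms. The proof uses a colouring of the right-angled $120$-cell adapted to its discrete Hopf fibration.
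\end{abstract}

\maketitle

\section*{Introduction}

Millson proved in \cite{Millson} that arithmetic hyperbolic manifolds of the simplest type, which include all the four-dimensional arithmetic ones, have congruence covers with positive first Betti number. The opposite problem, that of finding large hyperbolic manifolds whose first homology is small or prescribed, has mostly been studied in dimension three. There, rational homology spheres occur in infinite towers \cite{CD,BE}, and every finite group acts freely on one of them \cite{CL}. Infinite families with $b_1=0$ also exist in dimension seven \cite{BC}.
\par
Dimension four is harder because hyperbolic Dehn filling is not available, and the homology of a finite cover is usually out of control. Ma and Zheng \cite{MZ} classified the $56$ orientable small covers of the right-angled $120$-cell, and these include manifolds with $b_1=0$. Battista and Martelli \cite{BM} found infinitely many closed hyperbolic four-manifolds with bounded (and positive) $b_1$. To our knowledge, it was open whether infinitely many closed orientable ones have $b_1=0$.
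\\
\par
In this paper we answer this question, and show more generally that away from the prime $2$ the first homology of hyperbolic four-manifolds is as arbitrary as that of finitely presented groups. Set $\Lambda=\matZ[1/2]$. A group $K$ is \emph{$\Lambda$-perfect} if $H_1(K;\Lambda)=0$, or equivalently if every homomorphism from $K$ to a $\Lambda$-module is zero.

\begin{thm}
For every finitely presented group $G$ there are a closed orientable hyperbolic four-manifold $M$ and a surjection $\pi_1(M)\rightarrow G$ with $\Lambda$-perfect kernel. All these manifolds can be chosen to cover a single one, of Euler characteristic $136$.
\end{thm}

The content of the statement is the condition on the kernel. It implies that the cover $M'$ of $M$ corresponding to any subgroup $G'<G$ satisfies
\begin{equation}\label{covers}
H_1(M';\Lambda)\cong H_1(G';\Lambda).
\end{equation}
Taking $G$ finite and $G'$ trivial, we obtain a four-dimensional version of the theorem of Cooper and Long \cite{CL}.

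\begin{cor}\label{free}
Every finite group acts freely and isometrically on a closed orientable hyperbolic four-manifold whose first integral homology is a finite $2$-group.
\end{cor}

Taking a group with property (T) gives a quantitative form of the vanishing of $b_1$. For spectral gaps on $1$-forms in dimension three, see \cite{AAGLZ,Zung}.

\begin{cor}\label{gap}
There are $\varepsilon>0$ and an infinite tower of finite covers of a closed orientable hyperbolic four-manifold such that, on every manifold in the tower, all eigenvalues of the Hodge Laplacian on $1$-forms are at least $\varepsilon$.
\end{cor}

For a closed three-manifold $Y$ with $\dim H_1(Y;\matZ/\ell)\geq5$, the Golod--Shafarevich inequality forces the pro-$\ell$ completion of $\pi_1(Y)$ to be infinite (cf. \cite{Lub}). In dimension four there is no such constraint at odd primes.

\begin{cor}\label{completions}
For $M$ and $G$ as in the Theorem, $\pi_1(M)$ and $G$ have the same pro-$\ell$ completion for every odd prime $\ell$. For every complex affine algebraic group $\mathbf{L}$, the scheme $\Hom(G,\mathbf{L})$ is a union of connected components of $\Hom(\pi_1(M),\mathbf{L})$.
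\end{cor}

The simplest instances of the construction are explicit enough to determine the whole cohomology ring.

\begin{cor}\label{geography}
For all integers $n>2b\geq0$ there is a closed orientable hyperbolic four-manifold whose cohomology ring with coefficients in $\Lambda$ is that of
\begin{equation*}
\#^b(S^1\times S^3)\ \#^{68n+b-1}(S^2\times S^2).
\end{equation*}
\end{cor}

Our method gives no control at the prime $2$, and our manifolds have uniformly bounded injectivity radius. We therefore do not decide whether a closed hyperbolic four-manifold can have $H_1(M;\matZ)=0$, nor whether $b_1=0$ is compatible with arbitrarily large injectivity radius.
\\
\par
The group $G$ enters through a theorem of Panov and Petrunin \cite{PP}, who realize it as the fundamental group of the space underlying a hyperbolic three-orbifold tiled by right-angled dodecahedra. Kapovich and Millson \cite{KM} used the same theorem to study representation varieties of three-manifold groups. For an orbifold the kernel is generated by involutions, so it is automatically $\Lambda$-perfect. The difficulty is to remove the torsion without creating new homology. We do this by regarding the dodecahedron as a facet of the $120$-cell, and colouring the $120$-cell so that certain graphs of facets stay connected when that facet and its neighbours are deleted. The colouring is described in Section \ref{rings}, and the homology is computed in Section \ref{groups}.
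\par
Colourings go back to \cite{Vesnin,DJ}, and were used in \cite{FKR} to build infinite families of hyperbolic rational homology three-spheres. The relation between connectedness and $b_1$ is the degree-one case of the formula of Suciu--Trevisan and Choi--Park (see \cite{CP}), of which we need a twisted version. Colours alternating along the rings of the discrete Hopf fibration appear, for a different purpose, in the work of Lin and Martelli \cite{LM}.

\vspace{0.4cm}

\section{Rings of dodecahedra in the right-angled $120$-cell}\label{rings}

In this section we recall the decomposition of the $120$-cell into twelve rings, define the colouring, and prove the connectedness property that we need. Pictures of the rings can be found in \cite{SchSeg}.

\subsection{The $120$-cell}
Let $P\subset\matH^4$ be the regular right-angled $120$-cell. Its facets are right-angled dodecahedra, and we identify them with the elements of the binary icosahedral group $I$ in the unit quaternions. Two facets $x,y$ are adjacent exactly when $x^{-1}y$ has real part $\cos(\pi/5)$, which is the largest real part of an element of $I\setminus\{1\}$. Left and right multiplications by $I$ preserve adjacency.
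\par
The reflection group $W$ of $P$ has generators $s_x$ for $x\in I$, with relations $s_x^2=1$, and $s_xs_y=s_ys_x$ for adjacent $x,y$. Every non-trivial element of finite order is conjugate to a product of distinct pairwise adjacent generators, and so is an involution. The orbifold Euler characteristic is
\begin{equation*}
\chi(W)=1-\frac{120}{2}+\frac{720}{4}-\frac{1200}{8}+\frac{600}{16}=\frac{17}{2}.
\end{equation*}

\subsection{The twelve rings}
The neighbours of $1$ are the elements $\cos(\pi/5)+w\sin(\pi/5)$, where $w$ runs over the vertices of a regular icosahedron in the imaginary quaternions. Conjugation by such an element is the rotation by $2\pi/5$ about $w$, and $I$ acts by conjugation as the full rotation group of the icosahedron. Fix a vertex $u$, and set
\begin{equation*}
p=\cos(\pi/5)+u\sin(\pi/5),\qquad h(x)=xux^{-1}.
\end{equation*}
The map $h$ sends $I$ onto the twelve vertices of the icosahedron. Its fibers are the cosets $x\langle p\rangle$, which have ten elements each and are called \emph{rings}. The facets $x$ and $xp$ are \emph{consecutive}, and two rings are \emph{adjacent} if they lie over adjacent vertices.

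\begin{lemma}\label{neighbours}
The neighbours of a facet $x$ are $xp$, $xp^{-1}$, and two consecutive facets in each of the five rings adjacent to that of $x$.
\end{lemma}
\begin{proof}
By left multiplication we may assume $x=1$. The axes $w=\pm u$ give $p^{\pm1}$. Otherwise $u$ is adjacent to $w$ or to $-w$, so the rotation by $2\pi/5$ about $w$ sends $u$ to an adjacent vertex. The other ten neighbours thus lie in the five adjacent rings. Conjugation by $p$ permutes these rings cyclically, so each contains two neighbours. A ring is the vertex set of a regular decagon, and these two are the vertices where a linear function (the real part) is maximal. Hence they are consecutive.
\end{proof}

If $y$ and $yp$ are the neighbours of $x$ in an adjacent ring, we call the step from $x$ to $yp$ \emph{forward} and the step from $x$ to $y$ \emph{backward}. These notions are invariant under left multiplication by $I$ and under right multiplication by $p$. Since $yp$ is adjacent to both $x$ and $xp$, the reverse of a forward step is backward, and conversely.
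\par
Orient the icosahedron. Three forward steps around a positively oriented face send $x$ to $xp^m$ for some $m\in\matZ/10$. By invariance, $m$ depends neither on the face nor on $x$. If $r$ of the three steps are instead backward, the result is
\begin{equation}\label{monodromy}
x\longmapsto xp^{m-r}.
\end{equation}

\subsection{The colouring}\label{colouring}
Denote the neighbours of $u$ by $A_i$ and those of $-u$ by $B_i$, in cyclic order with $i\in\matZ/5$, so that $A_i$ is adjacent to $B_i$ and $B_{i+1}$. Let $y_i$ and $y_ip$ be the neighbours of $1$ over $A_i$. The set of neighbours of $1$ is then
\begin{equation*}
L=\{p^{-1},\ y_0,\dots,y_4,\ y_0p,\dots,y_4p,\ p\}.
\end{equation*}
It spans an icosahedral graph, dual to the dodecahedral facet $1$. In this graph the $y_i$ form the pentagon around $p^{-1}$, and the $y_ip$ form the pentagon around $p$.
\par
We divide the vertices of the original icosahedron into four classes:
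\begin{equation*}
C_1=\{u,B_2,B_4\},\quad C_2=\{A_0,A_2,-u\},\quad C_3=\{A_1,A_3,B_0\},\quad C_4=\{A_4,B_1,B_3\}.
\end{equation*}
Adjacent vertices lie in different classes. The union of any two classes spans a connected graph, as the following six paths show:
\begin{equation}\label{paths}
\begin{array}{lll}
(A_0,u,A_2,B_2,-u,B_4), & (B_2,A_1,u,A_3,B_4,B_0), & (u,A_4,B_4,B_3,B_2,B_1),\\[2pt]
(-u,B_0,A_0,A_1,A_2,A_3), & (A_4,A_0,B_1,-u,B_3,A_2), & (A_1,B_1,B_0,A_4,A_3,B_3).
\end{array}
\end{equation}
Let $V=(\matZ/2)^4$ have basis $c_1,c_2,c_3,d$, and set $c_4=c_1+c_2+c_3$. We define $\lambda\colon I\rightarrow V$ by colouring each ring over $C_k$ alternately with $c_k$ and $c_k+d$. There are two ways of doing this on each ring. The vertices $A_0$ and $A_2$ are in the same class, and we require only that
\begin{equation}\label{parity}
\lambda(y_2)=\lambda(y_0)+d.
\end{equation}
Any three of the $c_k$ are independent modulo $d$. It follows from (\ref{parity}) that
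\begin{equation}\label{span}
\text{for every $j$, the colours of $y_0p^j,\dots,y_4p^j$ span $V$.}
\end{equation}

Pairwise adjacent facets have independent colours. Indeed, they lie in at most three rings, which are over different classes, and each ring contains at most two of them. At most one ring contains two, because $x$ and $xp$ have only one common neighbour in an adjacent ring.
\par
We also write $\lambda\colon W\rightarrow V$ for the homomorphism $s_x\mapsto\lambda(x)$. Its kernel $\Gamma$ is torsion-free by the previous paragraph. It preserves the orientation, since the functional equal to $1$ on $c_1,c_2,c_3$ and to $0$ on $d$ takes the value $1$ on all colours. Thus $\matH^4/\Gamma$ is a closed orientable hyperbolic manifold, with Euler characteristic $16\cdot17/2=136$.

\subsection{Connectedness away from a facet}
Let $O=I\setminus(L\cup\{1\})$ be the set of facets disjoint from the facet $1$. For a linear functional $\omega\colon V\rightarrow\matZ/2$, set
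\begin{equation*}
I_\omega=\{x\in I\mid\omega(\lambda(x))=1\},\qquad O_\omega=O\cap I_\omega.
\end{equation*}
We regard sets of facets as graphs, with the edges given by adjacency.

\begin{lemma}\label{connected}
If $\omega\neq0$, then $O_\omega$ is connected and every element of $L$ has a neighbour in $O_\omega$.
\end{lemma}
\begin{proof}
For the second claim, it suffices that the colours of the neighbours in $O$ of each element of $L$ span $V$. For $p$ and $p^{-1}$ this follows from (\ref{span}), applied to the facets $y_ip^2$ and $y_ip^{-1}$ respectively. Each of $y_i$ and $y_ip$ has a neighbour in $O$ over $A_i$, and two consecutive neighbours in $O$ over each of $B_i$ and $B_{i+1}$. Their colours span $V$ too.
\par
We turn to connectedness, and suppose first that $\omega(d)=0$. Then $\omega$ equals $1$ on two or four of the $c_k$, so by (\ref{paths}) the set $I_\omega$ is the union of the rings over a connected subgraph of the icosahedron. Passing to $O$ deletes three consecutive facets over $u$ and two consecutive facets over each $A_i$, so what remains of each ring is connected. Two adjacent rings are joined by ten disjoint forward steps, and at most five of these are lost. Hence $O_\omega$ is connected.
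\\
\par
Suppose now that $\omega(d)=1$. Then $I_\omega$ contains every other facet of each ring. By Lemma \ref{neighbours}, $h$ makes $I_\omega$ a five-fold cyclic cover of the icosahedral graph, on which $\langle p^2\rangle$ acts by right multiplication. The five lifts of an oriented edge are all forward or all backward, and we call the edge forward or backward accordingly.
\par
Let $D_0$ be the union of the five faces containing $-u$. Let $D$ be the disc obtained by adding to $D_0$ the five faces $A_iB_iB_{i+1}$. It has ten faces, ten interior edges and ten boundary edges. We claim that the cover has non-trivial monodromy around some face of $D$.
\par
If not, by (\ref{monodromy}) all ten positively oriented faces have the same number $r$ of backward edges. Each interior edge is backward for exactly one of its two faces. Therefore $10r=10+\beta$, where $\beta$ is the number of backward edges in $\partial D$. So $\beta$ is $0$ or $10$, and the boundary path
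\begin{equation*}
(A_0,B_1,A_1,B_2,A_2)
\end{equation*}
has $\beta'\in\{0,4\}$ backward edges. On the other hand, the two forward steps from $y_i$ over $(A_i,B_{i+1},A_{i+1})$ end at $y_{i+1}p^t$, where $t$ does not depend on $i$ because conjugation by $p$ permutes the $y_i$ cyclically. The lift of our path starting at $y_0p^j\in I_\omega$ thus ends at $y_2p^{j+2t-\beta'}\in I_\omega$. As $\beta'$ is even, $y_2p^j\in I_\omega$ as well. This contradicts (\ref{parity}) and proves the claim.
\par
Let $Z$ be the part of $I_\omega$ lying over $D_0$; it is contained in $O_\omega$. If some face of $D_0$ has non-trivial monodromy, then $Z$ is connected because $5$ is prime. Otherwise $Z$ consists of five sheets, and some face $A_iB_iB_{i+1}$ has non-trivial monodromy. Each of the five elements of $I_\omega$ over $A_i$ then joins two different sheets, and together they arrange the sheets in a cycle of length five. Only one of these elements belongs to $L$. In both cases, $Z$ lies in a single component of $O_\omega$.
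\par
Finally, every element of $O_\omega$ over some $A_i$ has a neighbour in $Z$. An element of $O_\omega$ over $u$ is of the form $p^j$ with $2\leq j\leq8$. Its neighbours $y_0p^j$ and $y_0p^{j+1}$ are both in $O$, and one of them is in $O_\omega$. So $O_\omega$ is connected.
\end{proof}

\vspace{0.4cm}

\section{Group-theoretic aspects}\label{groups}

Let $\Delta<W$ be the subgroup generated by the $s_x$ with $x\in L$. It is the reflection group of the regular right-angled dodecahedron in $\matH^3$. Killing all the other generators defines a retraction $\rho\colon W\rightarrow\Delta$. The colours of the facets in $O$ span $V$, so the map
\begin{equation*}
(\lambda,\rho)\colon W\longrightarrow V\times\Delta
\end{equation*}
is surjective. For a subgroup $N<\Delta$ we write $\Gamma_N=\Gamma\cap\rho^{-1}(N)$, so that $\rho(\Gamma_N)=N$. All our results follow from the next statement.

\begin{prop}
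If $N<\Delta$ is $\Lambda$-perfect and $\lambda(N)=V$, then $\Gamma_N$ is $\Lambda$-perfect.
\end{prop}

\subsection{The cocycle equations}
We prove the Proposition. Let $k$ be any $\Lambda$-module. We have $W/\Gamma_N=V\times\Delta/N$, and since $2$ is invertible the $k$-valued functions on this set decompose according to the characters of $V$. Shapiro's lemma gives
\begin{equation*}
\Hom(\Gamma_N,k)=H^1(\Gamma_N;k)=\bigoplus_{\omega\colon V\rightarrow\matZ/2}H^1(W;U_\omega).
\end{equation*}
Here $U_\omega$ is the module of all functions $\Delta/N\rightarrow k$, on which $g\in W$ acts as $(-1)^{\omega(\lambda(g))}\rho(g)$. A cocycle $z$ with values in $U_\omega$ is determined by the elements $z_x=z(s_x)$, and the relations of $W$ give
\begin{equation}\label{cocycle}
(1+s_x)z_x=0,\qquad (1-s_y)z_x=(1-s_x)z_y\quad\text{for adjacent }x,y.
\end{equation}
If $x\notin L$, then $s_x$ acts as $-1$ when $x\in I_\omega$ and as $+1$ otherwise. In the latter case $z_x=0$.
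\par
If $\omega=0$, the cocycle therefore vanishes on all the generators killed by $\rho$, and descends to $\Delta$. Hence $H^1(W;U_0)=H^1(\Delta;U_0)=\Hom(N,k)=0$.
\par
Let $\omega\neq0$. By (\ref{cocycle}) we have $z_x=z_y$ for adjacent $x,y\in O_\omega$, so by Lemma \ref{connected} all these elements equal a single $f\in U_\omega$. After subtracting the coboundary $g\mapsto(1-g)f/2$, we may assume that $z_y=0$ for all $y\in O$. Each $x\in L$ has a neighbour $y\in O_\omega$, and (\ref{cocycle}) gives $2z_x=0$. Only the value $z_1$ on the facet $1$ is left. Applying (\ref{cocycle}) to $1$ and its twelve neighbours, we find that the function $z_1$ is fixed by $\Delta$.
\par
Choose $g\in N$ with $\omega(\lambda(g))=1$. For every $\delta\in\Delta$, the element $\delta g\delta^{-1}$ fixes the coset $\delta N$ and acts with the sign $-1$. Thus $z_1(\delta N)=-z_1(\delta N)$, so $z_1=0$. This shows that $H^1(W;U_\omega)=0$, and completes the proof of the Proposition. \qed

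\subsection{Realizing a finitely presented group}
Panov and Petrunin \cite{PP} prove that for every finitely presented group $G$ there is a finite-index subgroup $H<\Delta$ such that the topological space $\matH^3/H$ has fundamental group $G$. By Armstrong's theorem \cite{Arm}, this means that
\begin{equation*}
G\cong H/T,
\end{equation*}
where $T$ is generated by the elements of $H$ with a fixed point. These have order at most two, so $T$ is $\Lambda$-perfect. The condition $\lambda(T)=V$ need not hold, and we arrange it as follows.

\begin{lemma}\label{folding}
There are an index-two subgroup $\Delta'<\Delta$ and a surjection $\mu\colon\Delta'\rightarrow\Delta$ such that $\ker\mu$ is generated by involutions and $\lambda(\ker\mu)=V$.
\end{lemma}
\begin{proof}
Let $\tau=s_{p^{-1}}$, and let $\Delta'$ be the reflection group of the double of the dodecahedron along the face fixed by $\tau$. It is generated by the eleven $s_x$ with $x\in L\setminus\{p^{-1}\}$, together with
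\begin{equation*}
t_i=\tau s_{y_ip}\tau\quad(i\in\matZ/5),\qquad t_\infty=\tau s_p\tau.
\end{equation*}
The commutation relations involving the new generators say that $t_i$ commutes with $t_{i\pm1}$, with $t_\infty$, and with two of the $s_{y_j}$. Every $s_{y_j}$ occurs in one of these relations.
\par
Add the relations $t_\infty=1$ and $t_it_{i+1}=1$. The five $t_i$ become a single involution which is required to commute exactly with the five $s_{y_j}$, so we recover the presentation of $\Delta$. This defines $\mu$. Its kernel is generated by the conjugates of the involutions $t_\infty$ and $t_it_{i+1}$. The image of the kernel under $\lambda$ contains $\lambda(p)$ and all sums $\lambda(y_ip)+\lambda(y_jp)$. It therefore contains $d$ by (\ref{parity}), and then also $c_1$, $c_2+c_3$ and $c_3+c_4=c_1+c_2$. These span $V$.
\end{proof}

\begin{proof}[Proof of the Theorem]
With $H$ and $T$ as above, set $H'=\mu^{-1}(H)$ and $N=\mu^{-1}(T)$. The group $N$ is an extension of two $\Lambda$-perfect groups, so it is $\Lambda$-perfect, and $\lambda(N)=V$ by Lemma \ref{folding}. Since $H'$ has finite index in $\Delta$, the manifold $M=\matH^4/\Gamma_{H'}$ is a finite cover of $\matH^4/\Gamma$. The surjection
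\begin{equation*}
\Gamma_{H'}\longrightarrow H'/N\cong G
\end{equation*}
has kernel $\Gamma_N$, which is $\Lambda$-perfect by the Proposition.
\end{proof}

\subsection{The corollaries}
Write $K$ for the kernel in the Theorem. The exact sequence
\begin{equation*}
H_1(K;\Lambda)\rightarrow H_1(M';\Lambda)\rightarrow H_1(G';\Lambda)\rightarrow0
\end{equation*}
gives (\ref{covers}), and hence Corollary \ref{free}. For the next proof we use the standard passage from vanishing of cohomology to a spectral gap by means of ultraproducts (cf. \cite{BN}).

\begin{proof}[Proof of Corollary \ref{gap}]
Take $G=\mathrm{SL}_3(\matZ)$. It is infinite and residually finite. It also has property (T), so $H^1(G;U)=0$ for every orthogonal representation $U$ on a Hilbert space \cite{BHV}. We show that a single $\varepsilon$ works for all covers of $M$ corresponding to finite-index subgroups of $G$.
\par
Otherwise there are finite-index subgroups $G_j<G$ and, on the corresponding covers, eigenforms of degree one and unit $L^2$ norm whose eigenvalues tend to zero. We view them as $\pi_1(M)$-equivariant $1$-forms $\eta_j$ on $\matH^4$ with values in $\ell^2(G/G_j)$. Apply the interior elliptic estimates to each component and sum the squares. This bounds $\eta_j$ and each of its derivatives uniformly in $j$. The pointwise ultralimit $\eta$ is therefore a smooth equivariant $1$-form with values in the Hilbert ultraproduct $U$ of the $\ell^2(G/G_j)$. It has unit $L^2$ norm over $M$ and is annihilated by the Laplacian. Integrating by parts on $M$, we get $d\eta=0$ and $d^*\eta=0$.
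\par
Write $\eta=df$ on $\matH^4$. The constants $f(\gamma x)-\gamma f(x)$ form a cocycle on $\pi_1(M)$ with values in $U$. As $K$ acts trivially on $U$, the restriction of this cocycle to $K$ is a homomorphism, hence zero. So the cocycle descends to $G$, where it is a coboundary. After adding a constant, $f$ is equivariant, and
\begin{equation*}
\int_M|\eta|^2=\int_M\langle f,d^*\eta\rangle=0,
\end{equation*}
a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{completions}]
A homomorphism from $K$ to a group having a finite normal series whose quotients are $\Lambda$-modules is trivial. This applies to finite $\ell$-groups for $\ell$ odd, which proves the first statement. It also applies to the kernel of $\mathbf{L}(R)\rightarrow\mathbf{L}(\matC)$, for any Artin local $\matC$-algebra $R$ with residue field $\matC$. Hence every deformation over $R$ of a representation that factors through $G$ still factors through $G$. The closed immersion $\Hom(G,\mathbf{L})\rightarrow\Hom(\pi_1(M),\mathbf{L})$ thus induces isomorphisms of completed local rings at all closed points, so it is also an open immersion.
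\end{proof}

\begin{proof}[Proof of Corollary \ref{geography}]
The facets $p,y_1,y_3$ are pairwise non-adjacent. Killing the other nine generators maps $\Delta$ onto $F=\matZ/2*\matZ/2*\matZ/2$. The kernel is generated by involutions, and $\lambda$ maps it onto $V$ by (\ref{span}) with $j=1$. By the Proposition, the surjection $\Gamma\rightarrow F$ has $\Lambda$-perfect kernel.
\par
Let the three generators of $F$ act on $\{1,\dots,n\}$ as $(12)(34)\cdots$, as $(23)(45)\cdots$, and as the identity. The action is transitive and involves $n-1$ transpositions in all. Since $n>2b$, we have $n-1+b\leq3\lfloor n/2\rfloor$, so by pairing up fixed points of the three involutions we can add exactly $b$ transpositions. Let $F'$ be a point stabilizer for the resulting action. The quotient of the Bass--Serre tree of $F$ by $F'$ is homotopy equivalent to a connected graph with $n$ vertices and one edge for each transposition. Thus $F'$ is the free product of a free group of rank $b$ and some copies of $\matZ/2$.
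\par
The corresponding $n$-fold cover $X$ of $\matH^4/\Gamma$ has $\chi(X)=136n$, and $H_1(X;\Lambda)=\Lambda^b$ by (\ref{covers}). By Poincar\'e duality and universal coefficients $H^*(X;\Lambda)$ is free, with $b_2(X)=2(68n+b-1)$. All classes in $H^1(X;\matQ)$ are pulled back from the virtually free group $F'$, so products of two classes of degree one vanish. By duality, so do the products $H^1\times H^2\rightarrow H^3$.
\par
It remains to identify the intersection form. The reflection $s_1$ lies in $\ker\rho$, so it normalizes $\pi_1(X)$ and induces an orientation-reversing involution of $X$. Its two eigenspaces split $H^2(X;\Lambda)$, and each is isotropic. As the form is unimodular, they are dual to each other. Hence over $\Lambda$ the form is a sum of $68n+b-1$ hyperbolic planes.
\end{proof}

\vspace{0.4cm}

\begin{thebibliography}{AAGLZ24}

\bibitem[AAGLZ24]{AAGLZ} A. Abdurrahman, A. Adve, V. Giri, B. Lowe and J. Zung, \emph{Hyperbolic 3-manifolds with uniform spectral gap for coexact 1-forms}, preprint (2024).

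\bibitem[Arm68]{Arm} M. A. Armstrong, \emph{The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. 64 (1968).

\bibitem[BC17]{BC} N. Bergeron and L. Clozel, \emph{Sur la cohomologie des vari\'et\'es hyperboliques de dimension 7 trialitaires}, Israel J. Math. 222 (2017).

\bibitem[BE06]{BE} N. Boston and J. S. Ellenberg, \emph{Pro-$p$ groups and towers of rational homology spheres}, Geom. Topol. 10 (2006).

\bibitem[BHV08]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[BM22]{BM} L. Battista and B. Martelli, \emph{Hyperbolic 4-manifolds with perfect circle-valued Morse functions}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem[BN15]{BN} U. Bader and P. W. Nowak, \emph{Cohomology of deformations}, J. Topol. Anal. 7 (2015).

\bibitem[CD06]{CD} F. Calegari and N. M. Dunfield, \emph{Automorphic forms and rational homology 3-spheres}, Geom. Topol. 10 (2006).

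\bibitem[CL00]{CL} D. Cooper and D. D. Long, \emph{Free actions of finite groups on rational homology 3-spheres}, Topology Appl. 101 (2000).

\bibitem[CP17]{CP} S. Choi and H. Park, \emph{On the cohomology and their torsions of real toric objects}, Forum Math. 29 (2017).

\bibitem[DJ91]{DJ} M. W. Davis and T. Januszkiewicz, \emph{Convex polytopes, Coxeter orbifolds and torus actions}, Duke Math. J. 62 (1991).

\bibitem[FKR23]{FKR} L. Ferrari, A. Kolpakov and A. W. Reid, \emph{Infinitely many arithmetic hyperbolic rational homology 3-spheres that bound geometrically}, Trans. Amer. Math. Soc. 376 (2023).

\bibitem[KM17]{KM} M. Kapovich and J. J. Millson, \emph{On representation varieties of 3-manifold groups}, Geom. Topol. 21 (2017).

\bibitem[LM26]{LM} F. Lin and B. Martelli, \emph{Symplectic four-manifolds and hyperbolic $\pi$-orbifolds}, arXiv:2610.15698.

\bibitem[Lub83]{Lub} A. Lubotzky, \emph{Group presentation, $p$-adic analytic groups and lattices in $\mathrm{SL}_2(\matC)$}, Ann. of Math. 118 (1983).

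\bibitem[Mil76]{Millson} J. J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).

\bibitem[MZ21]{MZ} J. Ma and F. Zheng, \emph{Orientable hyperbolic 4-manifolds over the 120-cell}, Math. Comp. 90 (2021).

\bibitem[PP12]{PP} D. Panov and A. Petrunin, \emph{Telescopic actions}, Geom. Funct. Anal. 22 (2012).

\bibitem[SS15]{SchSeg} S. Schleimer and H. Segerman, \emph{Puzzling the 120-cell}, Notices Amer. Math. Soc. 62 (2015).

\bibitem[Ves87]{Vesnin} A. Yu. Vesnin, \emph{Three-dimensional hyperbolic manifolds of L\"obell type}, Siberian Math. J. 28 (1987).

\bibitem[Zun24]{Zung} J. Zung, \emph{Expansion and torsion homology of 3-manifolds}, preprint (2024).

\end{thebibliography}

\end{document}
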